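\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\Ha}{\mathcal{H}^{2}}
\newcommand{\om}{\omega}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\inn}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Elastic cavities and one plane wave]{On the determination of elastic
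cavities and rigid bodies by one plane wave}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the scattering of a time-harmonic plane wave by an obstacle $D$ in
a three-dimensional isotropic elastic solid. We prove that the far-field
pattern of one pressure wave, with an arbitrary fixed direction, determines a
traction-free cavity among all $C^{2}$ cavities, unless the frequency belongs
to a set of zero logarithmic capacity depending on $D$. Poisson's ratio is
assumed to be non-zero, but nothing is assumed about the size, the shape or the
number of components. Outside a countable set of frequencies, $D$ is the
largest obstacle consistent with the data. The same results hold for rigid
bodies, with a pressure or a shear wave, and in that case the countable set is
discrete. The main step is to show that, outside a countable set of
frequencies, a surface on which the total field satisfies the boundary
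condition at one frequency has this property at all frequencies.
\end{abstract}

\maketitle

\section{Introduction}

Let $D\subseteq\R^{3}$ be a compact obstacle with connected exterior
$\Omega=\R^{3}\setminus D$, and consider the scattering problem for the Navier
equation
\begin{equation}\label{eq:main}
\left\{\begin{array}{ll}
\mu\Delta u+(\lambda+\mu)\nabla\dv u+\om^{2}u=0 & \text{in }\Omega,\\
\B u=0 & \text{on }\partial D,\\
u-u^{i}\text{ is radiating.} &
\end{array}\right.
\end{equation}
Here $\lambda$ and $\mu$ are the Lam\'e constants, $\om>0$ is the frequency and
$u^{i}$ is a plane wave. The quantity $\B u$ is the traction if $D$ is a cavity
and the displacement if $D$ is a rigid body.

We ask whether the far-field pattern of this single wave determines $D$. This
is the elastic form of Schiffer's problem, which was posed for sound-soft
acoustic obstacles \cite{CK}.

Uniqueness with infinitely many elastic waves goes back to H\"ahner and Hsiao
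\cite{HH}. The results for one wave are mainly of two kinds. First, for rigid
bodies one may assume that the obstacles are small or close to each other
\cite{GM,RSS}, as was done in acoustics by Colton and Sleeman \cite{CS} and by
Stefanov and Uhlmann \cite{SU}. This relies on a lower bound for Dirichlet
eigenvalues, which has no counterpart for the traction condition. Second, one
may restrict the shape. Rigid balls and convex polyhedra are treated in
\cite{HKS}, and rigid polygons in \cite{EH}. For cavities, Hu, Rana and
Vashisth \cite{HRV} have recently proved uniqueness for connected polygons in
the plane.\footnote{Uniqueness at every frequency is announced in the earlier
preprint \cite{GL}. We have not verified its argument and do not use it. In the
setting of the present paper such a statement is false for rigid bodies when
$\lambda=-\mu$, see Remark~\ref{rem:sharp}.}

In acoustics, some restriction is now known to be necessary. For any prescribed
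plane wave, distinct obstacles with the same far-field pattern have been
constructed by Wu and Yang \cite{WY}, by Diao, Liu and Tao \cite{DLT} and, in
the plane, by Yin \cite{Yin}.

In this paper we restrict the frequency and leave the geometry free. We show
that every $C^{2}$ cavity or rigid body is determined by one wave, among all
obstacles of the same type, if the frequency avoids a set of zero capacity. The
order of the quantifiers is essential. Two \emph{given} obstacles that are
distinguished at some frequency are distinguished outside a discrete set,
simply by analyticity; see \cite[\S1.2]{WY} for an almost sure result of
H.~Liu on fixed pairs of acoustic obstacles. Here the second obstacle may depend
on the frequency, and it ranges over an uncountable family.

The idea of the proof is as follows. The boundary of a competing obstacle
contains a surface on which $\B u=0$. This surface lies in the zero set of a
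function $F$, which is the determinant of the stress for cavities and the
displacement for rigid bodies. It also lies in the zero set of the complex
conjugate of $F$. If the surface moved with the frequency, these two functions
would vanish on a common complex hypersurface in the variables $(x,\om)$. We
continue this hypersurface to complex points $x$ far upstream of the obstacle,
where causality and the maximum principle exclude it. For competitors contained
in $D$, we also prove that the region into which $u$ can be continued is
essentially independent of the frequency.

Several ingredients come from earlier work. Holomorphic dependence on the
frequency is used to control the zeros of solutions in \cite{Al}. The
continuation arguments are variants of classical theorems of Hartogs and of the
cross theorem of Siciak \cite{Si}. The final orthogonality argument, in the
region between two obstacles, is that of Schiffer \cite{CK}.

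Some questions are not answered here. We do not know whether exceptional
frequencies actually occur for cavities, nor whether the exceptional set is
always countable. For cavities the proof does not cover shear waves or
$\lambda=0$, since the incident stress is then a singular matrix. It also does
not cover dimension two, where $u$ has a branch point at $\om=0$.

The paper is structured as follows. Section~\ref{sec:main} contains the setting
and the main results. In Section~\ref{sec:complex} we study the surfaces on
which $\B u=0$. In Section~\ref{sec:inverse} we apply this study to the inverse
problem. The properties of the direct problem that are stated in
Section~\ref{sec:complex} are proved in Section~\ref{sec:navier}.

\section{Main results}\label{sec:main}

Let $\mu>0$ and $\lambda+2\mu>0$. We write
\[
\sigma(v)=\lambda(\dv v)I+\mu(\nabla v+\nabla v^{T}),\qquad
Lv=\dv\sigma(v)=\mu\Delta v+(\lambda+\mu)\nabla\dv v,
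\]
and set $a=\mu^{-1/2}$ and $b=(\lambda+2\mu)^{-1/2}$. The dot product on
$\C^{3}$ is bilinear, $B_{t}=\{x\in\R^{3}:|x|<t\}$, and $\Ha$ is the
two-dimensional Hausdorff measure. Fix a unit vector $\theta\in\R^{3}$ and the
incident wave
\[
u^{i}(x,\om)=p\,e^{i\om c\,\theta\cdot x}.
\]
It is either a pressure wave ($c=b$, $p=\theta$) or a shear wave ($c=a$,
$p\in\C^{3}\setminus\{0\}$, $p\cdot\theta=0$). Throughout the paper we are in
one of the following two cases, and $\nu$ denotes a unit normal.
\begin{itemize}
\item[(C)] \emph{Cavities}: $\B v=\sigma(v)\nu$, $3\lambda+2\mu>0$,
$\lambda\ne0$, and $u^{i}$ is a pressure wave.
\item[(R)] \emph{Rigid bodies}: $\B v=v$, and $u^{i}$ is a pressure or a shear
wave.
\end{itemize}

\begin{defn}
An \emph{obstacle} is the closure $D$ of a non-empty bounded open set with
$C^{2}$ boundary, such that $\R^{3}\setminus D$ is connected.
\end{defn}

An obstacle may have several components. We shall use the following classical
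facts \cite{KGBB,HH}. For $\om>0$, problem \eqref{eq:main} with the Kupradze
radiation condition has a unique solution $u(\cdot,\om)$, the \emph{total
field}. With $\hat x=x/|x|$,
\[
u-u^{i}=|x|^{-1}\bigl(e^{i\om b|x|}u_{p}^{\infty}(\hat x)
+e^{i\om a|x|}u_{s}^{\infty}(\hat x)\bigr)+O(|x|^{-2}),
\]
where $u_{p}^{\infty}$ is normal and $u_{s}^{\infty}$ is tangent to the unit
sphere. The \emph{far-field pattern} is
$u_{D}^{\infty}(\om)=u_{p}^{\infty}+u_{s}^{\infty}$. By Rellich's lemma, if two
obstacles have the same far-field pattern at $\om$, then their total fields
agree in the unbounded component of their common exterior. By elliptic
regularity \cite{ADN}, $u\in W^{2,q}(\Omega\cap B_{t})$ for all $q<\infty$ and
all large $t$. In particular, $u$ is $C^{1}$ up to $\partial D$.

\subsection{Uniqueness with one wave}

A subset of $\C$ is \emph{polar}, or of zero logarithmic capacity, if some
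subharmonic function $\not\equiv-\infty$ equals $-\infty$ on it. Points are
polar, and so are countable unions of polar sets. Polar sets have Hausdorff
dimension zero \cite[Chapter~5]{AG}. In particular, a polar subset of $\R$ has
Lebesgue measure zero.

\begin{thm}\label{thm:polar}
Assume \textup{(C)} or \textup{(R)}, and let $D$ be an obstacle. There exists a
polar set $E(D)\subseteq(0,\infty)$ with the following property. If
$\om\in(0,\infty)\setminus E(D)$ and $D'$ is any obstacle with
$u_{D'}^{\infty}(\om)=u_{D}^{\infty}(\om)$, then $D'=D$.
\end{thm}

A smaller exceptional set suffices to exclude the competitors that are not
contained in $D$.

\begin{thm}\label{thm:countable}
Assume \textup{(C)} or \textup{(R)}, and let $D$ be an obstacle. Then
\[
\Sigma(D)=\{\om>0:u_{D'}^{\infty}(\om)=u_{D}^{\infty}(\om)
\text{ for some obstacle }D'\not\subseteq D\}
\]
is at most countable. In case \textup{(R)}, the set $\Sigma(D)\cap(0,M]$ is
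finite for every $M>0$.
\end{thm}

\begin{rem}
For $\om\notin\Sigma(D)$, the obstacle $D$ is recovered from the data as the
largest obstacle with the measured far-field pattern. Moreover, if
$\om\notin\Sigma(D)\cup\Sigma(D')$, then
$u_{D}^{\infty}(\om)=u_{D'}^{\infty}(\om)$ implies $D=D'$.
\end{rem}

\subsection{Sound-soft obstacles}

Take $\mu=1$, $\lambda=-1$ and a pressure wave in case (R). Then $L=\Delta$,
and $u$ is the product of $\theta$ and the acoustic total field of the
sound-soft obstacle $D$. This gives the following special case.

\begin{cor}\label{cor:soft}
Theorems \ref{thm:polar} and \ref{thm:countable}, including the finiteness
assertion, hold for sound-soft obstacles in $\R^{3}$ and the incident wave
$e^{i\om\theta\cdot x}$.
\end{cor}

\begin{rem}\label{rem:sharp}
Neither exceptional set can be omitted from Corollary~\ref{cor:soft}. Indeed,
by \cite[Theorem~1.1]{WY}, for all $\om$ and $\theta$ there are sound-soft
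obstacles $D_{1}\subsetneq D_{2}$ with analytic boundaries and equal far-field
patterns. Thus $\om\in\Sigma(D_{1})$, while $D_{2}$ has a strictly smaller
competitor.
\end{rem}

\section{Complex frequencies and the zeros of the total field}
\label{sec:complex}

In this section the obstacle $D$ is fixed. In Subsections \ref{sub:analytic}
and \ref{sub:navier} we collect what we need on analytic functions and on the
direct problem. In Subsection~\ref{sub:continuation} we continue the total
field into the obstacle. The remaining subsections lead to
Proposition~\ref{prop:persistence}, on which both theorems rest.

\subsection{Analytic functions}\label{sub:analytic}

The next lemma is classical. Part (1) can be found in \cite[\S2.9]{Kl}, part
(2) is the Brelot--Cartan convergence theorem \cite[\S5.7]{AG}, and part (3)
follows from Hartogs' lemma \cite[Chapter~2]{Kl}.

\begin{lem}\label{lem:hartogs}
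Let $X\subseteq\C^{m}$ be open and connected, and let $c_{\alpha}$,
$\alpha\in\N^{d}$, be holomorphic on $X$. Assume that the functions
$\psi_{j}=j^{-1}\log\max_{|\alpha|=j}|c_{\alpha}|$ are locally uniformly bounded
above. Let $\psi=\limsup_{j}\psi_{j}$, and let $\psi^{*}$ be its upper
semicontinuous regularization.
\begin{enumerate}
\item The function $\psi^{*}$ is plurisubharmonic or identically $-\infty$.
\item If $m=1$, then $\psi=\psi^{*}$ outside a polar set.
\item If $\psi\le-\log t$ on $X$, then $\sum c_{\alpha}y^{\alpha}$ converges
locally uniformly on $X\times\{\max_{k}|y_{k}|<t\}$.
\end{enumerate}
\end{lem}

A \emph{hypersurface} in an open subset of $\C^{4}$ is a closed complex analytic
subset of pure dimension three. We use the following standard facts
\cite{Ch,Ho}. The decomposition of an analytic set into irreducible components
is locally finite. A proper analytic subset of an irreducible set has smaller
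dimension. A hypersurface in a convex open set is the zero set of a single
holomorphic function.

Let $X\subseteq\C^{3}$ be open. We call a subset of $X\times\C$
\emph{stationary} if it is invariant under translations of the last variable,
namely if it has the form $A\times\C$. The irreducible components of a
stationary analytic set are stationary.

\begin{lem}\label{lem:propagation}
Let $X'\subseteq X\subseteq\C^{3}$ be non-empty convex open sets, and let $Z$
be a proper analytic subset of $X\times\C$. The following are equivalent.
\begin{enumerate}
\item Every irreducible hypersurface of $X\times\C$ contained in $Z$ is
stationary.
\item Every irreducible hypersurface of $X'\times\C$ contained in $Z$ is
stationary.
\end{enumerate}
\end{lem}

\begin{proof}
Assume (1). An irreducible hypersurface $Y'\subseteq Z$ of $X'\times\C$ lies in
a three-dimensional irreducible component $Y$ of $Z$. It is then an irreducible
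component of the stationary set $Y\cap(X'\times\C)$, and so it is stationary.

Assume (2), and let $Y\subseteq Z$ be an irreducible hypersurface of
$X\times\C$. If $Y$ meets $X'\times\C$, it contains a stationary hypersurface
of $X'\times\C$. Then $Y$ meets each of its translates in dimension three, and
therefore coincides with them.

Suppose now that $Y$ does not meet $X'\times\C$. Write $Y=\{h=0\}$. The set
$X_{0}=\{x\in X:h(x,0)\ne0\}$ contains $X'$ and is connected. For $x\in X_{0}$,
expand $1/h(x,\om)=\sum c_{j}(x)\om^{j}$. By the Cauchy estimates,
Lemma~\ref{lem:hartogs} applies on $X_{0}$. Since $1/h(x,\cdot)$ is entire for
$x\in X'$, we have $\psi^{*}=-\infty$ on $X'$, and hence on $X_{0}$. Thus the
series converges on $X_{0}\times\C$, and $h$ has no zeros there. It follows that
$Y$ is an irreducible component of the stationary hypersurface
$(X\setminus X_{0})\times\C$.
\end{proof}

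\subsection{The Navier equation}\label{sub:navier}

The outgoing fundamental solution of $-(L+\om^{2})$ is given by Stokes' formula
\cite[Chapter~4]{AR}. With $s=|x|$ and $n=x/s$, it reads
\begin{multline}\label{eq:stokes}
\Gamma_{\om}(x)=\frac{1}{4\pi s}\Bigl(b^{2}e^{i\om bs}\,n\otimes n
+a^{2}e^{i\om as}(I-n\otimes n)\\
+(3n\otimes n-I)\int_{b}^{a}te^{i\om ts}\,dt\Bigr).
\end{multline}
It is entire in $\om$, and it is a fundamental solution for every $\om\in\C$.
The following two results are proved in Section~\ref{sec:navier}.

\begin{prop}\label{prop:direct}
The map $\om\mapsto u(\cdot,\om)$ extends meromorphically to $\C$, with values
in $H^{1}(\Omega\cap B_{t})$ for every large $t$. Its poles and their orders do
not depend on $t$, and all the poles lie in $\{\im\om<0\}$. There are
$\rho>0$, with $D\subseteq B_{\rho}$, and a meromorphic function $g$ with values
in $L^{2}(B_{\rho};\C^{3})$ such that
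\begin{equation}\label{eq:representation}
u(x,\om)=u^{i}(x,\om)+\int_{B_{\rho}}\Gamma_{\om}(x-z)g(z,\om)\,dz,
\qquad|x|>\rho.
\end{equation}
Every pole of $g$ is a pole of $u$ of at least the same order, and
\begin{equation}\label{eq:gbound}
\|g(\cdot,\om)\|_{L^{2}}\le Ce^{C|\om|}\frac{|\om|}{\im\om},\qquad\im\om>0.
\end{equation}
In case \textup{(C)} we have $u(\cdot,0)=\theta$ and $g(\cdot,0)=0$.
\end{prop}

Let $\Delta(x_{0},t)\subseteq\C^{3}$ denote the polydisc with center $x_{0}$
and radii $t$.

\begin{lem}\label{lem:radius}
Let $\om\in\C$. A solution of $(L+\om^{2})v=0$ in $x_{0}+B_{d}$ extends
holomorphically to $\Delta(x_{0},d/20)$. If $v$ is an entire function of $\om$
with values in $H^{1}_{\mathrm{loc}}$, the extension is holomorphic on
$\Delta(x_{0},d/20)\times\C$.
\end{lem}

Fix an entire function $\delta$ whose zeros, with multiplicities, are the poles
of $u$, and set
\[
U(x,\om)=\delta(\om)u(x,\om).
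\]
Note that $\delta(\om)\ne0$ when $\im\om\ge0$.

\subsection{Continuation into the obstacle}\label{sub:continuation}

\begin{defn}
An \emph{exterior domain} is a connected open set $W\subseteq\R^{3}$ with
bounded complement. We denote by $E_{W}$ the set of $\om>0$ for which
$(L+\om^{2})v=0$ has a solution in $W$ that equals $u(\cdot,\om)$ for large
$|x|$.

We say that $W$ is \emph{regular} if there is $U_{W}\colon W\times\C\to\C^{3}$,
equal to $U$ for large $|x|$, which near each $x_{0}\in W$ is the restriction
of a holomorphic function on a set $\Delta(x_{0},\epsilon)\times\C$.
\end{defn}

By analytic continuation, $U_{W}$ is unique and satisfies
$(L+\om^{2})U_{W}=0$. By Lemma~\ref{lem:radius}, $\Omega$ is regular and
$U_{\Omega}=U$.

The continuation of wave fields into a scatterer is a classical subject, see
\cite{KSS}. The next result says that, apart from a polar set of frequencies,
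continuation to $W$ is possible either always or never. Its proof is the usual
one for the cross theorem \cite{Si}.

\begin{prop}\label{prop:continuation}
Let $W$ be an exterior domain. If $E_{W}$ is not polar, then $W$ is regular.
\end{prop}

\begin{proof}
For $\om\in E_{W}$, let $v_{\om}$ be the extension of $u(\cdot,\om)$ to $W$.
Let $W'$ be the set of $x_{0}\in W$ for which there are $\epsilon>0$ and a
holomorphic function $V$ on $\Delta(x_{0},\epsilon)\times\C$ with
\[
V(x,\om)=\delta(\om)v_{\om}(x),\qquad
x\in\Delta(x_{0},\epsilon)\cap\R^{3}\subseteq W,\quad\om\in E_{W}.
\]
Since $E_{W}$ is uncountable, $V$ is determined by this identity. Hence these
local functions agree on overlaps, and it is enough to show that $W'=W$. The
set $W'$ contains all points of large norm, where we can take $V=U$.

Take $x_{0}\in W'$ and set $d=\min(1,\dist(x_{0},\R^{3}\setminus W))$. Expand
$V=\sum c_{\alpha}(\om)(x-x_{0})^{\alpha}$. The coefficients are entire. By the
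Cauchy estimates, Lemma~\ref{lem:hartogs} applies with $X=\C$, and
$\psi\le-\log(\epsilon/2)$ on $\C$. A subharmonic function that is bounded
above on $\C$ is constant, so $\psi^{*}$ is constant, possibly $-\infty$.

By Lemma~\ref{lem:radius}, $\psi\le-\log(d/20)$ on $E_{W}$. As $E_{W}$ is not
polar, $\psi=\psi^{*}$ at some point of $E_{W}$. Hence
$\psi\le\psi^{*}\le-\log(d/20)$ everywhere, and $V$ extends to
$\Delta(x_{0},d/20)\times\C$. Thus $W'$ contains
$\Delta(x_{0},d/20)\cap\R^{3}$. This shows that $W'$ is both open and closed in
$W$.
\end{proof}

\subsection{Common zeros far from the obstacle}\label{sub:far}

Define
\begin{equation}\label{eq:F}
F=\det\bigl((i\om)^{-1}\sigma(U)\bigr)\quad\text{in case (C)},\qquad
F=U\quad\text{in case (R)}.
\end{equation}
In case (C) there is no pole at $\om=0$, because $U(\cdot,0)$ is constant. Set
\[
F^{\sharp}(x,\om)=\overline{F(\bar x,\bar\om)}.
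\]
At real points, $F$ and $F^{\sharp}$ have the same zeros. We study their common
complex zeros over the convex open set
\[
\F=\{y-r\theta:y\in\C^{3},\ |y|<1,\ r\in H\},\qquad
H=\{r\in\C:\re r>r_{*}\}.
\]
The number $r_{*}\ge10(1+\rho)$ will be fixed below. The constants in the
estimates do not depend on it.

Let $x=y-r\theta\in\F$, $z\in B_{\rho}$ and $\zeta=(y-z)/r$. Then
$|\zeta|\le1/10$, and
\[
(x-z)\cdot(x-z)=r^{2}(1-2\theta\cdot\zeta+\zeta\cdot\zeta)\ne0.
\]
Hence $|x-z|$ extends from the real points of $\F$ to a holomorphic function
$s$ on $\F$. It satisfies $|s-r|\le C$ and $|s|\ge|r|/2$, and $n=(x-z)/s$ is
bounded. By \eqref{eq:representation}, $F$ and $F^{\sharp}$ are therefore
holomorphic on $\F\times\C$.

If $\im(\om r)\ge0$, formula \eqref{eq:stokes} gives
\[
|\Gamma_{\om}(x-z)|+|\nabla\Gamma_{\om}(x-z)|\le C|r|^{-1}e^{C|\om|},
\]
whereas $|e^{i\om c\,\theta\cdot x}|\ge e^{c\im(\om r)-c|\om|}$. In case (C),
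\[
(i\om)^{-1}\sigma(u^{i})=b\,(\lambda I+2\mu\,\theta\otimes\theta)\,
e^{i\om b\,\theta\cdot x},
\]
and the matrix $\lambda I+2\mu\,\theta\otimes\theta$ is invertible, its
eigenvalues being $\lambda$, $\lambda$ and $\lambda+2\mu$. Thus, in both cases,
$F$ can vanish at a point with $\delta(\om)\neq0$ only if the contribution of
the integral in \eqref{eq:representation} is at least a fixed multiple of
$|e^{i\om c\,\theta\cdot x}|$.

Put $m(\om)=\|\om^{-1}g(\cdot,\om)\|_{L^{2}}$ in case (C), and
$m(\om)=\|g(\cdot,\om)\|_{L^{2}}$ in case (R). By
Proposition~\ref{prop:direct}, $m$ is locally bounded away from the poles of
$u$, and it satisfies the bound \eqref{eq:gbound}. Apply the previous paragraph
at $(x,\om)$ and at $(\bar x,\bar\om)$. We find that every common zero
$(y-r\theta,\om)$ of $F$ and $F^{\sharp}$ satisfies
\begin{equation}\label{eq:balance}
|r|e^{c|\im(\om r)|}\le
\begin{cases}
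Ce^{C|\om|}m(\om)&\text{if }\im(\om r)\ge0\text{ and }\delta(\om)\ne0,\\
Ce^{C|\om|}m(\bar\om)&\text{if }\im(\om r)\le0\text{ and }\delta(\bar\om)\ne0.
\end{cases}
\end{equation}
Let $\Pi$ be the set of the poles of $u$ and of their conjugates. It is closed,
discrete and disjoint from $\R$.

\begin{lem}\label{lem:zeros}
There are a constant $C_{1}>0$ and, for each compact
$K\subseteq\C\setminus\Pi$, a constant $r_{K}$, such that every common zero
$(y-r\theta,\om)$ of $F$ and $F^{\sharp}$ with $|y|<1$ and $r\in H$ satisfies:
\begin{enumerate}
\item $|r|\le r_{K}$ if $\om\in K$;
\item $\im(\om)\im(\om r)\le C_{1}|\om|^{2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is immediate from \eqref{eq:balance}. For (2) we may assume that
$\im\om$ and $\im(\om r)$ are both positive or both negative. Then
\eqref{eq:balance} and \eqref{eq:gbound} give
\[
|r|\,|\im\om|\,e^{c|\im(\om r)|}\le C_{0}e^{C_{0}|\om|}|\om|
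\]
for some $C_{0}$. Hence either $c|\im(\om r)|\le C_{0}|\om|$ or
$|r|\,|\im\om|\le C_{0}|\om|$. Each of these implies (2), with
$C_{1}=\max(C_{0}/c,C_{0})$.
\end{proof}

From now on we fix $r_{*}>\max\bigl(10(1+\rho),2C_{1},r_{\{0\}}\bigr)$.

\begin{lem}\label{lem:far}
The set $\{F=F^{\sharp}=0\}$ contains no hypersurface of $\F\times\C$.
\end{lem}

\begin{proof}
Suppose that it contains a hypersurface through $(y-r_{0}\theta,\om_{0})$.
Keeping $y$ fixed and restricting a defining function, we obtain a holomorphic
function $h(r,\om)$ on $H\times\C$. Its zero set $Z$ contains
$(r_{0},\om_{0})$, and Lemma~\ref{lem:zeros} applies at all points of $Z$.
Since $r_{*}>r_{\{0\}}$, we have $\om\ne0$ on $Z$. In particular $h\not\equiv0$,
and $Z$ is an analytic curve.

\emph{Step 1: for every $M>0$, $r$ is bounded on $Z\cap\{|\om|\le M\}$.}
Around each point of $\Pi\cap\{|\om|\le M\}$ choose a closed disc $Q_{j}$ that
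meets neither $\R$ nor the rest of $\Pi$. Let $K$ be the union of the circles
$\partial Q_{j}$ and of $\{|\om|\le M\}\setminus\bigcup_{j}\inn Q_{j}$. The set
$T=\{r\in H:|r|>r_{K}\}$ is connected, and $h$ has no zeros in $T\times K$. By
the argument principle, the number of zeros of $h(r,\cdot)$ in $Q_{j}$ does not
depend on $r\in T$. For real $r$, Lemma~\ref{lem:zeros}(2) reads
$r(\im\om)^{2}\le C_{1}|\om|^{2}$, and this fails on all of $Q_{j}$ when $r$ is
large. So the number of zeros is zero. Hence $|r|\le r_{K}$ on
$Z\cap\{|\om|\le M\}$.

\emph{Step 2: the argument of $\om^{2}$ on $Z$.}
Write $w=\om^{2}$. We have
\[
2\im(\om)\im(\om r)=|w|\re r-\re(wr).
\]
Thus Lemma~\ref{lem:zeros}(2) gives
\begin{equation}\label{eq:halfplane}
\re(wr)\ge|w|(\re r-2C_{1})>0\qquad\text{on }Z.
\end{equation}
Therefore $w\notin(-\infty,0]$ on $Z$, and the principal logarithm
$\Log w=\log|w|+i\beta$ is holomorphic near $Z$. We claim that
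\begin{equation}\label{eq:argument}
\beta\,\im r\le\pi C_{1}\qquad\text{on }Z.
\end{equation}
Indeed, by \eqref{eq:halfplane},
\[
\im w\,\im r=\re w\,\re r-\re(wr)\le2C_{1}|w|,
\]
that is, $\sin\beta\,\im r\le2C_{1}$. We may assume $\beta\,\im r>0$. Then
$\im w\,\im r>0$, and \eqref{eq:halfplane} forces $\re w>0$. Hence
$|\beta|\le\frac{\pi}{2}|\sin\beta|$, and \eqref{eq:argument} follows.

\emph{Step 3: the maximum principle.}
Fix $r_{1}\in(r_{*},\re r_{0})$ and take $M>|\om_{0}|$. By Step 1, the set
$Z_{M}=Z\cap\{\re r\ge r_{1},\ |\om|\le M\}$ is compact. The function
\[
\Psi=\re\bigl((r-r_{1})(\log M^{2}-\Log w)\bigr)
=(\re r-r_{1})\log\frac{M^{2}}{|\om|^{2}}+\beta\,\im r
\]
is pluriharmonic near $Z$. By \eqref{eq:argument}, $\Psi\le\pi C_{1}$ at the
points of $Z_{M}$ where $\re r=r_{1}$ or $|\om|=M$.

Every point of $Z$ is the center of a non-constant holomorphic disc in $Z$. For
$\epsilon>0$, the function $\Psi+\epsilon(|r|^{2}+|\om|^{2})$ is subharmonic
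and nowhere locally constant along such a disc. It therefore has no local
maximum on $Z$, and its maximum over $Z_{M}$ is attained where $\re r=r_{1}$ or
$|\om|=M$. Letting $\epsilon\to0$, we obtain $\Psi\le\pi C_{1}$ on $Z_{M}$.
However, $\Psi(r_{0},\om_{0})\to+\infty$ as $M\to\infty$. This is a
contradiction.
\end{proof}

\subsection{Surfaces on which the boundary condition holds}

Let $W$ be a regular exterior domain. Define $F$ on $W\times\C$ by
\eqref{eq:F}, with $U_{W}$ in place of $U$. Set
\[
N=\{x\in W:F(x,\cdot)\equiv0\},\qquad
Z_{\om}=\{x\in W\setminus N:F(x,\om)=0\},\quad\om\in\R.
\]
The set $N$ is closed in $W$. By \eqref{eq:representation}, $F(x,1)\ne0$ for
large $|x|$. Hence $N$ is bounded, and it lies in the zero set of the
non-trivial real-analytic function $\phi=|F(\cdot,1)|^{2}$.

\begin{lem}\label{lem:thin}
For every compact $K\subseteq W\setminus N$ and every $M>0$, there are only
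finitely many $\om\in[0,M]$ with $\Ha(Z_{\om}\cap K)>0$.
\end{lem}

\begin{proof}
For each $x\in W$ choose a ball $X_{x}\subseteq\C^{3}$ centered at $x$, with
$X_{x}\cap\R^{3}\subseteq W$, such that $F$ extends holomorphically to
$X_{x}\times\C$. Then so does $F^{\sharp}$. These extensions agree on overlaps,
and none of them vanishes identically.

We claim that, for every $x\in W$, all irreducible hypersurfaces of
$X_{x}\times\C$ contained in $A=\{F=F^{\sharp}=0\}$ are stationary. Let
$x=-r\theta$ with $r$ real and large. Lemma~\ref{lem:propagation}, applied to
the inclusions of $X_{x}\cap\F$ in $\F$ and in $X_{x}$, reduces the claim for
$x$ to Lemma~\ref{lem:far}. In the same way, if $X_{x}\cap X_{x'}\ne\emptyset$,
the claim holds for $x$ if and only if it holds for $x'$. As $W$ is connected,
it holds everywhere.

Take $x_{0}\in W\setminus N$ and $\om_{0}\in\R$. No stationary subset of $A$
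contains $(x_{0},\om_{0})$. Hence the finitely many irreducible components of
$A$ through this point have dimension at most two. A small neighborhood of the
point meets no other component. On each of these components, either
$\om\equiv\om_{0}$ or all level sets of $\om$ have dimension at most one. Thus
there is a neighborhood $O$ of $x_{0}$ such that, for real $\om\ne\om_{0}$ close
to $\om_{0}$, the set $Z_{\om}\cap O$ consists of real points of a complex
analytic set of dimension at most one.

Apart from countably many points, such an analytic set is locally a holomorphic
graph over one coordinate. This coordinate is real at real points. So the real
points lie in a countable union of points and smooth arcs, and
$\Ha(Z_{\om}\cap O)=0$. The result follows from the compactness of
$K\times[0,M]$.
\end{proof}

\begin{prop}\label{prop:persistence}
Let $W$ be a regular exterior domain. There is an at most countable set
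$\Sigma_{W}\subseteq(0,\infty)$ with the following property. If
$S\subseteq W$ is a $C^{1}$ surface and $\B U_{W}(\cdot,\om)=0$ on $S$ for some
$\om\in(0,\infty)\setminus\Sigma_{W}$, then $\B U_{W}(\cdot,\om')=0$ on $S$ for
all $\om'\in\C$.
\end{prop}

\begin{proof}
The zero set of $\phi$ is covered by the sets
$\{\partial^{\alpha}\phi=0,\ \nabla\partial^{\alpha}\phi\ne0\}$. Hence $N$ is
contained in a countable union of connected real-analytic surfaces
$S_{j}\subseteq W$. Let $\Lambda_{j}$ be the set of $\om\in\C$ such that
$\B U_{W}(\cdot,\om)$ vanishes identically on $S_{j}$; the sign of the normal
plays no role. As the common zero set of a family of entire functions,
$\Lambda_{j}$ is either discrete or equal to $\C$.

Let $\Sigma_{W}$ consist of the $\om>0$ that satisfy $\Ha(Z_{\om})>0$ or belong
to some $\Lambda_{j}\ne\C$. It is at most countable by Lemma~\ref{lem:thin}.

Let $S$ and $\om$ be as in the statement. Then $F(\cdot,\om)=0$ on $S$; in case
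(C) this holds because the normal lies in the kernel of the stress. Thus
$S\setminus N$ is a relatively open subset of $S$ contained in the null set
$Z_{\om}$. It is therefore empty, and $S\subseteq\bigcup_{j}S_{j}$.

Each $S_{j}$ is a countable union of compact sets. By Baire's theorem, every
non-empty open subset of $S$ contains a non-empty open subset $S'$ that lies in
a single $S_{j}$. By invariance of domain, $S'$ is open in $S_{j}$. By
analyticity, $\om\in\Lambda_{j}$. Since $\om\notin\Sigma_{W}$, we have
$\Lambda_{j}=\C$. The conclusion therefore holds on a dense subset of $S$, and
by continuity on all of $S$.
\end{proof}

\section{Application to the inverse problem}\label{sec:inverse}

We first record a form of Betti's identity that allows two boundaries to meet
in an arbitrary way. We then prove the two theorems.

\subsection{Betti's identity outside two obstacles}

Let $D_{0}$ and $D_{1}$ be obstacles with exteriors $\Omega_{0}$ and
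$\Omega_{1}$, and let $G$ be the unbounded component of
$\Omega_{0}\cap\Omega_{1}$. The set $\partial G$ is the union of
\[
S_{0}=\partial G\cap\Omega_{1},\qquad S_{1}=\partial G\cap\Omega_{0},
\]
and a subset of $\partial D_{0}\cap\partial D_{1}$. Each point of
$\partial D_{j}$ has arbitrarily small neighborhoods whose intersection with
$\Omega_{j}$ is connected. Hence $S_{j}$ is a relatively open subset of
$\partial D_{j}$, possibly empty.

\begin{lem}\label{lem:betti}
For $j=0,1$, let $v_{j}$ be the total field of $D_{j}$ at the frequency
$\om_{j}>0$. Assume that $\B v_{0}=0$ on $S_{1}$ and $\B v_{1}=0$ on $S_{0}$.
Then, for large $t$,
\begin{equation}\label{eq:betti}
(\om_{1}^{2}-\om_{0}^{2})\int_{G\cap B_{t}}v_{0}\cdot\bar v_{1}\,dx
=\int_{\partial B_{t}}\bigl(\sigma(v_{0})\nu\cdot\bar v_{1}
-\sigma(\bar v_{1})\nu\cdot v_{0}\bigr)\,d\Ha.
\end{equation}
\end{lem}

\begin{proof}
Extend $v_{0}$ and $v_{1}$ to elements of $W^{2,4}_{\mathrm{loc}}(\R^{3})$, and
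set $J=\sigma(v_{0})\bar v_{1}-\sigma(\bar v_{1})v_{0}$. This field is
continuous and belongs to $W^{1,1}_{\mathrm{loc}}$. In $G$ it satisfies
$\dv J=(\om_{1}^{2}-\om_{0}^{2})v_{0}\cdot\bar v_{1}$.

Since $\Ha(\partial G)<\infty$, the set $G\cap B_{t}$ has finite perimeter. By
mollification, the Gauss--Green formula for such sets \cite[Chapter~3]{AFP}
applies to $J$. At $\Ha$-almost every point of the reduced boundary that lies on
$\partial D_{j}$, the measure-theoretic normal $\nu$ is normal to
$\partial D_{j}$, by the locality of approximate tangent planes
\cite[Chapter~2]{AFP}. Hence $\B v_{0}=\B v_{1}=0$, with this normal, almost
everywhere on the reduced boundary of $G$. Indeed, $\B v_{j}$ vanishes on
$\partial G\cap\partial D_{j}$ by \eqref{eq:main}, and on the rest of
$\partial G$ by assumption. Thus $J\cdot\nu=0$ almost everywhere on the reduced
boundary of $G$, and \eqref{eq:betti} follows.
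\end{proof}

In particular, \eqref{eq:betti} holds with $G=\Omega$ and
$v_{j}=u(\cdot,\om_{j})$, by taking $D_{0}=D_{1}=D$.

\subsection{Proof of Theorem \ref{thm:countable}}

We first show that $\Sigma(D)\subseteq\Sigma_{\Omega}$. Take
$\om\in(0,\infty)\setminus\Sigma_{\Omega}$ and an obstacle $D'$ with
$u_{D'}^{\infty}(\om)=u_{D}^{\infty}(\om)$. We apply Lemma~\ref{lem:betti} with
\[
(D_{0},\om_{0})=(D',\om),\qquad(D_{1},\om_{1})=(D,\om'),\qquad\om'\ne\om.
\]
By Rellich's lemma, $v_{0}=u(\cdot,\om)$ in $G$. These fields and their first
derivatives therefore agree on $\partial G$. It follows that $\B v_{0}=0$ on
$S_{1}$, and that $\B u(\cdot,\om)=0$ on $S_{0}\subseteq\Omega$. By
Proposition~\ref{prop:persistence}, $\B v_{1}=\B u(\cdot,\om')=0$ on $S_{0}$.
So \eqref{eq:betti} holds. Subtracting it from the same identity for $\Omega$,
we get
\[
\int_{\Omega\setminus G}u(x,\om)\cdot\overline{u(x,\om')}\,dx=0,
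\qquad\om'\ne\om.
\]
Let $\om'\to\om$. The real-analytic field $u(\cdot,\om)$ is non-zero almost
everywhere, so $\Omega\setminus G$ has measure zero. Its open subset
$\Omega\cap\inn D'$ is then empty, and $D'\subseteq D$. This proves the first
assertion.

Assume now (R), and take $W=\Omega$ in the definitions of $N$ and $Z_{\om}$. We
use the following observation. Let $P\subseteq\Omega$ be non-empty, bounded and
open, and suppose that $u(\cdot,\om)=0$ on $\partial P$. Then $u(\cdot,\om)$ is
a non-zero element of $H_{0}^{1}(P)$, so $\om^{2}$ is a Dirichlet eigenvalue of
$-L$ in $P$. Moreover,
\begin{equation}\label{eq:volume}
\om^{2}\int_{P}|u|^{2}\ge\min(\mu,\lambda+2\mu)\int_{P}|\nabla u|^{2}
\ge C^{-1}|P|^{-2/3}\int_{P}|u|^{2},
\end{equation}
by the Fourier transform and Poincar\'e's inequality.

If $\Omega\setminus N$ had a bounded component, every positive number would be
a Dirichlet eigenvalue of that component. This is impossible. Since $N$ is
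bounded, $\Omega\setminus N$ is therefore connected.

Fix $M>0$. By \eqref{eq:representation}, there is $t>\rho$ such that
$u(x,\om)\ne0$ for $|x|\ge t$ and $0\le\om\le M$. Take
$\om\in\Sigma(D)\cap(0,M]$, a corresponding obstacle $D'\not\subseteq D$, and
$G$ as above. The bounded open set $P=\Omega\setminus\overline{G}$ contains
$\Omega\cap\inn D'\ne\emptyset$. Since
$\partial P\subseteq\partial D\cup\partial G$, the field $u(\cdot,\om)$
vanishes on $\partial P$. Hence $P\subseteq B_{t}$. By \eqref{eq:volume},
$|P|\ge c_{0}$, where $c_{0}>0$ depends only on $M$, $\lambda$ and $\mu$.

The set $N$ has measure zero and $\Omega\setminus N$ is connected. So we can
choose, independently of $\om$, a connected open set
$O\Subset\Omega\setminus N$ such that $O\not\subseteq B_{t}$ and
$|(\Omega\cap B_{t})\setminus O|<c_{0}$. Suppose that
$\Ha(Z_{\om}\cap\overline{O})=0$. A relatively closed $\Ha$-null set does not
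disconnect a domain of $\R^{3}$, so $O\setminus Z_{\om}$ is connected. This set
does not meet $\partial P$ and is not contained in $P$. It is therefore disjoint
from $P$, which gives $|P|<c_{0}$, a contradiction.

Thus $\Ha(Z_{\om}\cap\overline{O})>0$ for every $\om\in\Sigma(D)\cap(0,M]$. By
Lemma~\ref{lem:thin}, there are only finitely many such $\om$. \qed

\subsection{Proof of Theorem \ref{thm:polar}}

Let $\W$ be the countable family of exterior domains that are the union of a
set $\{|x|>k\}$, $k\in\N$, and of finitely many open balls with rational
centers and radii. It is closed under finite unions, and every exterior domain
is the union of the members of $\W$ that it contains. If all these members are
regular, then the domain itself is regular, by the uniqueness of $U_{W}$.
Define
\[
E_{0}=\Sigma(D)\ \cup\bigcup_{W\in\W\text{ regular}}\Sigma_{W}\ \cup
\bigcup_{W\in\W\text{ not regular}}E_{W}.
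\]
This set is polar by Theorem~\ref{thm:countable} and Propositions
\ref{prop:continuation} and \ref{prop:persistence}.

Let $E_{1}$ be the set of $\om\in(0,\infty)\setminus E_{0}$ for which some
obstacle $D_{\om}\ne D$ satisfies
$u_{D_{\om}}^{\infty}(\om)=u_{D}^{\infty}(\om)$. We fix one such $D_{\om}$ for
each $\om\in E_{1}$. It is enough to prove that $E_{1}$ is at most countable,
since we can then take $E(D)=E_{0}\cup E_{1}$.

\emph{Step 1: continuation.}
Let $\om\in E_{1}$. Denote by $\Omega_{\om}$ the exterior of $D_{\om}$, and by
$v_{\om}$ its total field at the frequency $\om$. Since $\om\notin\Sigma(D)$, we
have $D_{\om}\subsetneq D$, and $v_{\om}=u(\cdot,\om)$ in $\Omega$. Thus
$\om\in E_{W}$ for every $W\in\W$ contained in $\Omega_{\om}$. As
$\om\notin E_{0}$, all these $W$ are regular. Hence $\Omega_{\om}$ is regular,
and $U_{\Omega_{\om}}(\cdot,\om)=\delta(\om)v_{\om}$.

Let $f_{\om}\in L^{2}(D;\C^{3})$ be equal to $v_{\om}$ in $D\setminus D_{\om}$
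and to zero in $D_{\om}$. The open set $(\inn D)\setminus D_{\om}$ is
non-empty, so $f_{\om}\ne0$.

\emph{Step 2: orthogonality.}
Take distinct $\om_{0},\om_{1}\in E_{1}$. We use the notation of
Lemma~\ref{lem:betti} with $D_{j}=D_{\om_{j}}$ and $v_{j}=v_{\om_{j}}$, and we
write $G=G(\om_{0},\om_{1})$. Since $G$ is an exterior domain,
$U_{\Omega_{0}}=U_{\Omega_{1}}$ on $G\times\C$. In particular
$U_{\Omega_{0}}(\cdot,\om_{1})=\delta(\om_{1})v_{1}$ in $G$, and so
\[
\B U_{\Omega_{0}}(\cdot,\om_{1})=0\qquad\text{on }
S_{1}\subseteq\partial D_{1}\cap\Omega_{0}.
\]
Each point of $S_{1}$ lies in some $W\in\W$ contained in $\Omega_{0}$. This $W$
is regular, and $\om_{1}\notin\Sigma_{W}$. By
Proposition~\ref{prop:persistence}, the last identity holds at every frequency.
At the frequency $\om_{0}$ it says that $\B v_{0}=0$ on $S_{1}$. By symmetry,
$\B v_{1}=0$ on $S_{0}$.

Hence \eqref{eq:betti} holds. We subtract from it the same identity for
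$\Omega\subseteq G$, and obtain
\begin{equation}\label{eq:orthogonal}
\int_{D\cap G(\om_{0},\om_{1})}f_{\om_{0}}\cdot\overline{f_{\om_{1}}}\,dx=0.
\end{equation}

\emph{Step 3: separability.}
The non-empty compact subsets of $D$ form a separable metric space for the
Hausdorff distance, and $L^{2}(D;\C^{3})$ is separable. Suppose that $E_{1}$ is
uncountable. Then the set of triples $(\om,D_{\om},f_{\om})$ has a non-isolated
point. Thus there are $\om_{0}\in E_{1}$ and
$\om_{k}\in E_{1}\setminus\{\om_{0}\}$, $k\ge1$, such that
$D_{\om_{k}}\to D_{\om_{0}}$ and $f_{\om_{k}}\to f_{\om_{0}}$.

Every $x\in\Omega_{\om_{0}}$ can be joined to infinity by a path at positive
distance from $D_{\om_{0}}$. Hence $x\in G(\om_{0},\om_{k})$ for large $k$. By
dominated convergence,
$\mathbf{1}_{G(\om_{0},\om_{k})}f_{\om_{0}}\to f_{\om_{0}}$ in $L^{2}$. Passing
to the limit in \eqref{eq:orthogonal} for the pairs $(\om_{0},\om_{k})$, we get
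$\|f_{\om_{0}}\|_{L^{2}}^{2}=0$. This contradicts Step 1. \qed

\section{The Navier equation}\label{sec:navier}

It remains to prove the results of Subsection~\ref{sub:navier}. The arguments
are standard. The parametrix below is the one used for the Laplacian in
\cite[Chapter~4]{DZ}.

\subsection{Meromorphic continuation}

Consider the form $\mathfrak{a}(v)=\int_{\Omega}\sigma(v):\nabla\bar v\,dx$. Its
domain is $H^{1}(\Omega;\C^{3})$ in case (C) and $H_{0}^{1}(\Omega;\C^{3})$ in
case (R). It dominates a positive multiple of
$\|\nabla v+\nabla v^{T}\|_{L^{2}}^{2}$ in case (C), and of
$\|\nabla v\|_{L^{2}}^{2}$ in case (R). By Korn's inequality, in both cases
\[
\|v\|_{H^{1}}^{2}\le C\bigl(\mathfrak{a}(v)+\|v\|_{L^{2}}^{2}\bigr).
\]
Let $\mathcal{A}\ge0$ be the associated self-adjoint operator. For $\im\om>0$,
set $\Res(\om)=(\mathcal{A}-\om^{2})^{-1}$. Since
$\dist(\om^{2},[0,\infty))\ge|\om|\im\om$, the field $v=\Res(\om)f$ satisfies
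\[
\|v\|_{L^{2}}\le\frac{\|f\|_{L^{2}}}{|\om|\im\om},\qquad
\mathfrak{a}(v)\le|\om|^{2}\|v\|_{L^{2}}^{2}+\|f\|_{L^{2}}\|v\|_{L^{2}}.
\]
Therefore
\begin{equation}\label{eq:resolvent}
\|\Res(\om)\|_{L^{2}\to H^{1}}\le\frac{C}{\im\om},\qquad\im\om>0,\ |\om|\ge1.
\end{equation}
The same bound holds for the free resolvent $\Res_{0}(\om)f=\Gamma_{\om}*f$.

\begin{lem}\label{lem:unique}
Let $\om\in\R$. Let $v$ be a weak solution of $(L+\om^{2})v=0$ in $\Omega$ and
$\B v=0$ on $\partial D$, with $v\in H^{1}(\Omega\cap B_{t})$ for all large
$t$. If $v=\Gamma_{\om}*f$ for large $|x|$, with $f\in L^{2}$ of compact
support, then $v=0$.
\end{lem}

\begin{proof}
If $\om>0$, the field $v$ is radiating, and this is the uniqueness for
\eqref{eq:main}. If $\om<0$, we apply the same argument to $\bar v$.

If $\om=0$, then $v=O(|x|^{-1})$ and $\nabla v=O(|x|^{-2})$. Let
$\eta_{t}=\eta(\cdot/t)$, where $\eta$ is a real cut-off function equal to $1$
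near the origin. Testing the equation with $\eta_{t}^{2}\bar v$ gives
$\mathfrak{a}(\eta_{t}v)=O(t^{-1})$. Hence $v$ is an infinitesimal rigid motion
of the connected set $\Omega$. As it decays at infinity, it vanishes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:direct}]
Choose $\rho$ with $D\subseteq B_{\rho}$, and real functions
$\chi_{0},\chi_{1},\chi_{2}\in C_{c}^{\infty}(B_{\rho})$ such that $\chi_{0}=1$
near $D$ and $\chi_{j+1}=1$ near $\supp\chi_{j}$. For $\tau\ge1$ and
$f\in L^{2}(\Omega\cap B_{\rho};\C^{3})$, set
\[
\mathcal{Q}(\om)f=(1-\chi_{0})\Res_{0}(\om)(1-\chi_{1})f
+\chi_{2}\Res(i\tau)\chi_{1}f,\qquad\om\in\C.
\]
This field satisfies the boundary condition. Moreover
$-(L+\om^{2})\mathcal{Q}(\om)=I+\mathcal{K}(\om)$, where
\[
\mathcal{K}(\om)=[L,\chi_{0}]\Res_{0}(\om)(1-\chi_{1})
-[L,\chi_{2}]\Res(i\tau)\chi_{1}
-(\om^{2}+\tau^{2})\chi_{2}\Res(i\tau)\chi_{1}.
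\]
By \eqref{eq:stokes} and elliptic regularity, $\mathcal{K}$ is an entire family
of compact operators on $L^{2}(\Omega\cap B_{\rho};\C^{3})$. By
\eqref{eq:resolvent}, we can fix $\tau$ so large that
$\|\mathcal{K}(i\tau)\|<1$. By the analytic Fredholm theorem,
$(I+\mathcal{K}(\om))^{-1}$ is meromorphic on $\C$.

Put $f(\om)=(L+\om^{2})((1-\chi_{0})u^{i})=-[L,\chi_{0}]u^{i}$, and define
\[
u=(1-\chi_{0})u^{i}+\mathcal{Q}(\om)(I+\mathcal{K}(\om))^{-1}f(\om),\qquad
g=[L,\chi_{0}](u-u^{i}).
\]
Both functions are meromorphic, and $u$ satisfies the equation and the boundary
condition. When $\im\om>0$, the kernel $\Gamma_{\om}$ decays exponentially, so
the range of $\mathcal{Q}(\om)$ lies in the domain of $\mathcal{A}$. Hence
\begin{equation}\label{eq:upper}
u=(1-\chi_{0})u^{i}+\Res(\om)f(\om),\qquad\im\om>0.
\end{equation}
In particular, $u$ has no poles in the open upper half-plane. For these $\om$,
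the field $(1-\chi_{0})(u-u^{i})$ belongs to $L^{2}(\R^{3})$, and
$-(L+\om^{2})$ maps it to $g$. Therefore
\begin{equation}\label{eq:cutoff}
(1-\chi_{0})(u-u^{i})=\Gamma_{\om}*g.
\end{equation}
By continuation this holds whenever $\om$ is not a pole, which gives
\eqref{eq:representation}. The function $g$ depends only on the restriction of
$u$ to $\Omega\cap B_{\rho}$. Together with \eqref{eq:cutoff}, this proves the
assertions on the poles of $g$ and on the independence of $t$.

Suppose that $u$ has a real pole. By \eqref{eq:cutoff}, the leading Laurent
coefficient satisfies the assumptions of Lemma~\ref{lem:unique}. It therefore
vanishes, which is a contradiction. So there are no real poles. For $\om>0$,
\eqref{eq:cutoff} shows that $u-u^{i}$ is radiating, so $u$ is the total field.

For $|\om|\ge1$, the bound \eqref{eq:gbound} follows from \eqref{eq:upper} and
\eqref{eq:resolvent}, since $\|u^{i}\|_{H^{1}(B_{\rho})}\le Ce^{C|\om|}$. For
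$|\om|\le1$, it holds because $g$ is bounded on the closed upper half-disc.

Finally, in case (C) the constant field $u^{i}(\cdot,0)=\theta$ has zero
traction. Lemma~\ref{lem:unique}, applied to $u(\cdot,0)-\theta$, gives
$u(\cdot,0)=\theta$. Hence $g(\cdot,0)=0$.
\end{proof}

\subsection{Analyticity in space}

\begin{proof}[Proof of Lemma \ref{lem:radius}]
Take $\chi\in C_{c}^{\infty}(x_{0}+B_{d})$ equal to $1$ on $x_{0}+B_{d/2}$. Then
$\chi v=-\Gamma_{\om}*[L,\chi]v$, and $[L,\chi]v$ is supported in
$\{z:|z-x_{0}|\ge d/2\}$. For such $z$ and for $x\in\Delta(x_{0},d/20)$, we have
$|x-x_{0}|<|z-x_{0}|/5$, and so
\[
\bigl|(x-z)\cdot(x-z)-|z-x_{0}|^{2}\bigr|\le\tfrac{1}{2}|z-x_{0}|^{2}.
\]
Thus $|x-z|$ has a holomorphic extension without zeros to
$\Delta(x_{0},d/20)$. By \eqref{eq:stokes}, $\Gamma_{\om}(x-z)$ is holomorphic
in $(x,\om)\in\Delta(x_{0},d/20)\times\C$. Both assertions follow by
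integrating in $z$.
\end{proof}

\end{document}
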